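\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}

\title{Graphs with no long claws: Containers for independent sets\\ and polynomial clique--stable set separators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The \emph{long claw} $S_{t,t,t}$ consists of three paths of length $t$ with a common end. Bourneuf, Masa\v{r}\'{i}kov\'{a}, Nadara, and Pilipczuk showed that an $S_{t,t,t}$-free graph has a balanced extended strip decomposition once a constant number of neighborhoods is deleted. These neighborhoods may contain most of the independent set one is looking for. We remove this loss: in polynomial time one can list induced subgraphs, each with a balanced extended strip decomposition, so that every independent set lies entirely in one of them. Consequently, \textsc{Maximum Weight Independent Set} and approximate counting of weighted independent sets take time $n^{O(\log n)}$ in these graphs.

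The underlying separation theorem holds whenever a subdivided star is excluded. It shows that every such class has clique--stable set separators of polynomial size.
\end{abstract}

\section{Introduction}

In \textsc{Maximum Weight Independent Set} (\textsc{MWIS}) we are given a vertex-weighted graph and seek a heaviest set of pairwise nonadjacent vertices. Alekseev~\cite{Alekseev} showed that the problem is NP-hard in $H$-free graphs unless each component of $H$ is a path or a subdivided claw. All remaining cases are conjectured to be polynomial.

Gartland and Lokshtanov~\cite{GL} gave a quasipolynomial algorithm for $P_t$-free graphs, and its running time was lowered to $n^{O(\log^2 n)}$ in~\cite{PPR}. For $S_{t,t,t}$-free graphs, Gartland et al.~\cite{GLMPPR} gave a quasipolynomial algorithm with a much higher power of $\log n$ in the exponent. Chudnovsky and Rz\k{a}\.zewski~\cite{CR} recently reached polynomial time when an induced biclique is excluded as well.

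The algorithms for long claws rest on an analog of Gy\'arf\'as' path argument, due to Majewski et al.~\cite{Majewski} and sharpened as follows. Definitions are in Section~\ref{sec:prelim}.

\begin{theorem}[Bourneuf, Masa\v{r}\'{i}kov\'{a}, Nadara, Pilipczuk~\cite{BMNP}]\label{thm:bmnp}
Given an $S_{t,t,t}$-free graph $G$ with nonnegative vertex weights, one can find in polynomial time a set $Q$ of at most $3t+11$ vertices and an extended strip decomposition of $G-N[Q]$ in which each particle has at most half of the total weight.
\end{theorem}

The difficulty in using Theorem~\ref{thm:bmnp} is that the solution may meet $N[Q]$ in exponentially many ways. One would rather delete a set that avoids the solution, and guess it from a short list.

Even when the set to be covered is a clique, this is a classical problem. A \emph{clique--stable set separator} of $G$ is a family of vertex sets such that, for each clique $K$ and each independent set $S$ disjoint from it, some member contains $K$ and avoids $S$. Yannakakis~\cite{Yannakakis}, studying linear programs for \textsc{MWIS}, showed that size $n^{O(\log n)}$ always suffices and asked whether polynomial size does. G\"o\"os~\cite{Goos} showed that it does not. Polynomial bounds are known for $P_5$-free graphs, for graphs excluding a split graph, and for graphs excluding both a path and its complement~\cite{BLT}. They are also known for claw-free graphs~\cite{BLMP}. The work of Chudnovsky and Seymour on subdivided claws~\cite{CSclaws} needs a second excluded graph.

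\medskip\noindent\textbf{Our Contribution.}
We show that the deletion in Theorem~\ref{thm:bmnp} can be made harmless to the solution at a polynomial cost.

\begin{theorem}\label{thm:containers}
For every fixed $t$ there is a polynomial-time algorithm for the following task. The input is an $S_{t,t,t}$-free graph $G$ with nonnegative vertex weights, none larger than half of the total. The output is a list of sets $Y\subseteq V(G)$, each with an extended strip decomposition of $G[Y]$, such that
\begin{itemize}
\item each particle has at most half of the total weight of $G$, and
\item each independent set of $G$ is contained in some $Y$ on the list.
\end{itemize}
\end{theorem}

The method answers Yannakakis' question positively for all paths and all long claws. It also applies to subdivided stars of higher degree, where \textsc{MWIS} is NP-hard.

\begin{theorem}\label{thm:cs}
For every subdivided star $H$, the $H$-free graphs have clique--stable set separators of polynomial size, computable in polynomial time.
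\end{theorem}

With Theorem~\ref{thm:containers}, plain recursion replaces the branching of~\cite{GLMPPR}. The resulting bound improves on~\cite{PPR} even for $P_t$-free graphs.

\begin{corollary}\label{cor:alg}
For every fixed $t$, \textsc{MWIS} can be solved in time $n^{O(\log n)}$ in $S_{t,t,t}$-free graphs. Moreover, given positive rationals $(\lambda_v)$ and $\xi$, a randomized algorithm approximates $\sum_{I\text{ independent}}\prod_{v\in I}\lambda_v$ within a factor $1\pm\xi$ with probability at least $3/4$. Its running time is $n^{O(\log n)}$ times a polynomial in $1/\xi$ and the input size.
\end{corollary}

We do not obtain a polynomial algorithm for \textsc{MWIS}, since the recursion has logarithmic depth. Our proofs use compactness and give no explicit dependence of the exponents on $t$.

Several ideas come from earlier work. The choice of a latest first neighbor in Claim~\ref{cl:first} descends from Farber's bound on the number of maximal independent sets~\cite{Farber}. Lemmas~\ref{lem:pack} and~\ref{lem:pair} are counterparts of results of Hajebi and Spirkl~\cite{HS} for graphs with no induced biclique. The way we combine them with Theorem~\ref{thm:bmnp} follows~\cite{CR}. Lemma~\ref{lem:tied} uses the double sampling argument for $\varepsilon$-nets~\cite{HW}. Minimax and sampling also drive the recent $3$-coloring algorithm of Huang and Zhou~\cite{HZ}.

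\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
We write $V=V(G)$, $N[X]$ for the closed neighborhood of $X$, and $N(X)=N[X]-X$. A set $F$ \emph{dominates} $X$ if $X\subseteq N[F]$. Two sets \emph{touch} if they intersect or are joined by an edge, and are \emph{anticomplete} otherwise. A \emph{bramble} is a family of pairwise touching connected sets.

Fix $t\geq3$. Let $T$ consist of $t$ paths of length $t$ with a common end, and let $d=|V(T)|=t^2+1$. Every subdivided star is an induced subgraph of $T$ for large $t$. \emph{From now on $G$ is $T$-free.} Then $G$ has no induced subdivision of $T$. Taking shortest paths also gives the following fact.
\begin{quote}
$(\ast)$ There is no vertex $v$ with pairwise anticomplete sets $D_1,\dots,D_t\subseteq V-\{v\}$ such that each $G[D_i\cup\{v\}]$ is connected and has a vertex at distance at least $t$ from $v$.
\end{quote}

\paragraph{Extended strip decompositions.}
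An \emph{extended strip decomposition} $(H,\eta)$ of $G$ partitions $V$ into possibly empty sets $\eta(x)$, $\eta(xy)$, $\eta(xyz)$, indexed by the vertices, edges, and triangles of a graph $H$. Each $\eta(xy)$ has two subsets $\eta(xy,x)$ and $\eta(xy,y)$, its \emph{interfaces}. Interfaces of distinct edges at the same vertex are complete to each other. Any other edge of $G$ between different parts joins $\eta(x)$ to $\eta(xy,x)$, or $\eta(xyz)$ to $\eta(xy,x)\cap\eta(xy,y)$. The \emph{particles} are the sets $\eta(x)$, $\eta(xyz)$, and
\begin{align*}
A^{\emptyset}_{xy}&=\eta(xy)-\eta(xy,x)-\eta(xy,y), &
A^{x}_{xy}&=\eta(x)\cup(\eta(xy)-\eta(xy,y)),\\
A^{xy}_{xy}&=\textstyle\eta(x)\cup\eta(y)\cup\eta(xy)\cup\bigcup_z\eta(xyz).
\end{align*}
Restricting $\eta$ to a subset of $V$ gives a decomposition of the induced subgraph.

\paragraph{Two known tools.}
Gy\'arf\'as' path argument~\cite{Gyarfas} shows that every bramble in a connected graph has an induced path touching all its members. Indeed, the members avoiding $N[P]$ lie in one component of $G-N[P]$, and one extends $P$ towards that component.

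\begin{lemma}[Liebenau, Pilipczuk, Seymour, Spirkl~\cite{LPSS}]\label{lem:mass}
For every $r$ there is $\varepsilon>0$ with the following property. Let $f$ be a monotone subadditive function on the subsets of $K\subseteq V$, with $f(\emptyset)=0<f(K)$. Then either $f(K\cap N[v])\geq\varepsilon f(K)$ for some $v\in K$, or $K$ has $r$ pairwise anticomplete subsets, each of value at least $\varepsilon f(K)$.
\end{lemma}
The case $r=2$ is proved in~\cite{LPSS} for every excluded subdivision of a caterpillar, hence for $T$. The general case follows by repeating it inside one of the two subsets.

\paragraph{Descriptions.}
Fix a linear order $\leq$ on $V$. An \emph{expression} is built from the sets $\{v\}$ and $\{u:u\leq v\}$ using union, intersection, complement, $N[\cdot]$, and the operation ``union of the components of $G[X]$ that meet $X'$''. Let $\ell(A)$ be the least number of basic sets and operations in an expression for $A$, not counting unions and intersections. Put $\ell(\emptyset)=0$. For fixed $k$, the sets with $\ell(A)\leq k$ can be listed in time $n^{O(k)}$.

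\paragraph{Bounded and unbounded quantities.}
To prove that some constant exists, we take a sequence of instances whose $i$th term fails for the constant $i$, and fix a nonprincipal ultrafilter on the indices. Every object is then a sequence, with one term per instance. Every assertion is meant to hold on a set of indices in the ultrafilter.

A quantity is \emph{bounded} if it is at most some constant. Otherwise it is \emph{unbounded} and exceeds every constant. We use two facts freely. First, among constantly many exhaustive cases, one holds. Second, if no choice of $x$ makes $g(x)$ unbounded, then one constant bounds $g(x)$ for all $x$, as we may choose $x$ maximizing $g$.

A set $A$ is \emph{definable} if $\ell(A)$ is bounded. If $Y$ is definable, then a set definable in $G[Y]$ is definable in $G$: intersect every subexpression with $Y$.

\section{The result}

A probability distribution $\kappa$ on $V$ is \emph{$\gamma$-sparse} if two independent samples are equal or adjacent with probability at most $\gamma$. A set $K$ is \emph{$\gamma$-tied} to a set $L$ if, for every $\gamma$-sparse distribution $\kappa$ on $K$, some $v\in L$ has $\kappa(N(v))\geq\gamma$. A clique is vacuously $\frac12$-tied to every set. Both main theorems follow from the next one.

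\begin{theorem}\label{thm:sep}
For all $t$ and $\gamma>0$ there is $c$ with the following property. If $S$ is an independent set of a $T$-free graph and $K\subseteq V-S$ is $\gamma$-tied to $S$, then some set $A$ with $\ell(A)\leq c$ satisfies $K\subseteq A\subseteq V-S$.
\end{theorem}

\subsection{Overview of the Proof}

We first show that a tied set is \emph{concentrated}: it does not have many anticomplete parts that are each difficult to dominate. The central step is Lemma~\ref{lem:describe}. It gives a short description of any concentrated set $Z$, with errors in only boundedly many components of $G-Z$.

To deal with those components, suppose that $K$ cannot be separated from $S$. Call a set \emph{hard} if its part of $S$ cannot be separated from $K$. There are few pairwise anticomplete connected hard sets. Otherwise we attach a long path to many of them and find a vertex of $K$ that completes a copy of $T$.

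It follows that some hard component cannot be split further by the deletions we allow. We take a Gy\'arf\'as path in it and cut this path into many subpaths, none of which can be detached from the component. These become the legs of a copy of $T$, a contradiction.

\subsection{Concentrated sets}

A set $Z$ is \emph{$(r,c)$-concentrated over $L$} if, among any $r$ pairwise anticomplete subsets of $Z$, one is dominated by at most $c$ vertices of $L$. By pigeonhole, a union of $u$ such sets is $(ur,uc)$-concentrated.

\begin{lemma}\label{lem:tied}
For every $\gamma>0$ there are $r,s$ with the following property. Let $L_1,\dots,L_s$ be sets, not necessarily distinct, with no edge between $L_i$ and $L_j$ for $i\neq j$. If $K$ is $\gamma$-tied to each $L_j$, then $K$ is $(r,s)$-concentrated over $\bigcup_jL_j$.
\end{lemma}
\begin{proof}
Choose $s\geq16/\gamma$ with $(s+1)^{2d}2^{-\gamma s/4}\leq1/4$, and then $r>16ds^d/\gamma$. Suppose that $Z_1,\dots,Z_r\subseteq K$ violate the conclusion.

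The average of any distributions on $Z_1,\dots,Z_r$ is $\frac1r$-sparse. By minimax, each $L_j$ therefore carries a distribution $\nu_j$ with
\[\frac1r\sum_{i=1}^r\min_{z\in Z_i}\nu_j(N(z))\geq\gamma .\]
By averaging, at least $\gamma r/2$ indices $i$ satisfy $\sum_j\nu_j(N(z))\geq\gamma s/2$ for all $z\in Z_i$. Fix such an $i$.

Draw $x_j,x'_j$ from $\nu_j$, all independently. Some $z\in Z_i$ is adjacent to no $x_j$. By Chebyshev's inequality, with probability at least $1/2$ this $z$ is adjacent to $x_j'$ for at least $\gamma s/4$ indices $j$.

Now condition on the unordered pairs $\{x_j,x'_j\}$. A fixed adjacency pattern on these vertices has both properties with probability at most $2^{-\gamma s/4}$. Hence, with probability at least $1/4$, the vertices of $Z_i$ realize more than $(s+1)^{2d}$ patterns. In that case, by the Sauer--Shelah lemma, their neighborhoods shatter a $d$-element subset of $\{x_1,\dots,x_s\}$ or of $\{x'_1,\dots,x'_s\}$. Both sets are independent.

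For some outcome this happens for at least $\gamma r/8>2ds^d$ indices $i$. So $d$ of the sets $Z_i$ shatter the same independent $d$-element set. Place one color class of $T$ in that set, and choose the vertices of the other class from distinct sets $Z_i$. This gives an induced $T$.
\end{proof}

\begin{lemma}\label{lem:common}
There are constants $\rho\geq2$, $r$, and $s$ such that, for pairwise anticomplete connected sets $B_1,\dots,B_\rho$, the set $K=\bigcap_iN(B_i)$ is $(r,s)$-concentrated over $\bigcup_iB_i$.
\end{lemma}
\begin{proof}
Take $r,s$ from Lemma~\ref{lem:tied} for $\gamma=1/(4d^3)$, and let $\rho=st^2$. It suffices to show that $K$ is $\gamma$-tied to the union of any $t^2$ of the sets. Index those sets as $B_{xy}$ for $xy\in E(T)$, and suppose that a distribution $\kappa$ violates the definition.

Draw independent samples $w_x$ from $\kappa$, for $x\in V(T)$. For each edge $xy$, with $x$ closer to the center, choose a shortest $w_x$--$w_y$ path with interior in $B_{xy}$. Let this choice depend only on $w_x$ and $w_y$. Mark the first $t$ interior vertices, or all of them if there are fewer.

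With probability at least $1-(d^2+t^3d)\gamma>0$, the samples are distinct and nonadjacent, and no marked vertex is adjacent to a sample other than an end of its path. Following each leg for $t$ steps from the central sample gives an induced $T$.
\end{proof}

Given an independent set $S$, call a subset of $V-S$ \emph{scattered} if it is independent and no two of its vertices have a common neighbor in $S$.

\begin{lemma}\label{lem:scattered}
For every $m$ there is $\gamma>0$ such that every $K\subseteq V-S$ with no scattered subset of size $m$ is $\gamma$-tied to $S$.
\end{lemma}
\begin{proof}
Let $u$ be the Ramsey number $R(m,d)$ and let $\gamma=1/(4u^3)$. Suppose that $\kappa$ violates the definition, and draw $u$ samples. For each pair with a common neighbor in $S$, mark the least such neighbor. With positive probability the samples are distinct and nonadjacent, and no marked vertex is adjacent to a third sample. By Ramsey's theorem, some $d$ samples pairwise have marked neighbors. This gives an induced subdivision of $K_d$, and hence of $T$.
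\end{proof}

\subsection{Describing a concentrated set}

\begin{lemma}\label{lem:describe}
For all $r,c$ there is $e$ with the following property. If $V$ is partitioned into $Z$ and $L$, and $Z$ is $(r,c)$-concentrated over $L$, then some $A\supseteq Z$ has $\ell(A)\leq e$ and meets at most $e$ components of $G[L]$.
\end{lemma}
\begin{proof}
Call the components of $G[L]$ \emph{blocks}. For $Y\subseteq V$, let $\delta(Y)$ be the least $k$ such that some $A\supseteq Z\cap Y$ has $\ell(A)\leq k$ and meets at most $k$ blocks. This function is monotone and subadditive.

Take a sequence of counterexamples, so that $\delta(V)$ is unbounded. A \emph{cell} is a definable set $Y$ with $\delta(Y)$ unbounded. Its \emph{fragments} are the components of $G[L\cap Y]$.

\begin{claim}\label{cl:first}
Let $Y$ be a cell and $k$ a constant. Let $\cR$ be a nonempty family of sets $R$ with $\ell(R)\leq k$ and $\delta(Y-R)\leq k$. Then some definable $C\subseteq L\cap Y$ meets every $R\in\cR$, and the fragments that $C$ meets but does not contain lie in boundedly many blocks.
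\end{claim}
\begin{proof}
Define an order $\prec$ on $L\cap Y$. List the fragments by their least vertices. List each fragment starting from its least vertex, keeping all initial segments connected.

For $R\in\cR$, let $A_R$ witness $\delta(Y-R)\leq k$, and let $E_R$ be the union of the blocks meeting $A_R$. Then $X_R=Y-R-A_R$ is contained in $L$. The set $(L\cap Y\cap R)-E_R$ is nonempty, since otherwise $A_R\cup(Y\cap R)$ would show that $\delta(Y)$ is bounded. Let $v_R$ be its $\prec$-first vertex, and let $u_R$ be the least vertex of the fragment containing $v_R$.

Let $C_R$ be the union of those components of $G[X_R\cup\{v_R\}]$ that contain a vertex $u\leq u_R$. This set is definable. It contains every $v\preceq v_R$ outside $E_R$, because the initial segment of the fragment of $v$ that ends at $v$ lies in $X_R\cup\{v_R\}$. It meets no fragment after that of $v_R$. So every fragment that $C_R$ meets but does not contain lies in $E_R$ or contains $v_R$.

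Select $R_0$ with $v_{R_0}$ last in $\prec$. For each block $B\subseteq E_{R_0}$ containing some $v_R$, also select the $R$ whose $v_R$ is last among those in $B$. For this $R$, the block $B$ is disjoint from $E_R$. Let $C$ be the union of the sets $C_R$ over these at most $k+1$ selections. Then $C$ contains $v_R$ for every $R\in\cR$.
\end{proof}

\begin{claim}\label{cl:avoid}
Let $Y_0,Y_1$ be cells, let $k$ be a constant, and let
$D=\{q\in Z\cap Y_0:\delta(Y_1-N[q])\leq k\}$.
Then $Y_0$ contains a cell disjoint from $D$.
\end{claim}
\begin{proof}
Assume that $D\neq\emptyset$. Apply Claim~\ref{cl:first} to $Y_1$ and the sets $N[q]\cap N[q']$ for $q,q'\in D$. We get a definable $X\subseteq L$ in which any two vertices of $D$ have a common neighbor. Thus for each $q\in D$, the definable set $R_q=N[q]\cup N[N(q)\cap X]$ contains $D$. If some $Y_0-R_q$ is a cell, we are done.

Otherwise let $Y=Y_0\cup X$. As $X\subseteq L$, the values $\delta(Y-R_q)$ are bounded. Apply Claim~\ref{cl:first} to $Y$ and the sets $R_q$, obtaining $C$, and put
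\[A=\bigl(Y\cap N[\,C\cup(N[C]\cap X)\,]\bigr)-C .\]
Since $C$ meets each $R_q$, we have $D\subseteq A$. Every vertex of $A\cap L$ lies in a fragment of $Y$ that $C$ meets but does not contain. Hence $\delta(A)$ is bounded, and $Y_0-A$ is the required cell.
\end{proof}

Say that $Y$ is \emph{sparse to} $Y'$ if $\delta(Y'\cap N[q])$ is bounded over all $q\in Z\cap Y$. This relation passes to subsets.

\begin{claim}\label{cl:embed}
For any cells $Y_0,\dots,Y_t$, not necessarily disjoint, there are $i<t$ and cells $Y\subseteq Y_i$ and $Y'\subseteq Y_{i+1}$ such that $Y$ is sparse to $Y'$.
\end{claim}
\begin{proof}
Suppose not. Root $T$ at its center, and give each vertex at depth $i$ the candidate cell $Y_i$. We embed the vertices in order of depth.

Let $U$ be the cell of the current vertex. Its children, if any, share one cell $U'$, since only the root has several children. Let $U_1,\dots,U_p$ be the cells of the other unembedded vertices. We seek $q\in Z\cap U$ for which $\delta(U'\cap N[q])$ and all $\delta(U_j-N[q])$ are unbounded.

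If there is none, then for some constant $k$ every $q\in Z\cap U$ makes one of these values at most $k$. Apply Claim~\ref{cl:avoid} $p$ times to shrink $U$ to a cell in which every $q\in Z$ has $\delta(U_j-N[q])>k$ for all $j$. This cell is sparse to $U'$, a contradiction. If there are no children, it is disjoint from $Z$, which is also impossible.

Embed the current vertex at $q$. Replace $U'$ by $U'\cap N(q)$ and each $U_j$ by $U_j-N[q]$. At the end we have an induced $T$.
\end{proof}

By Claim~\ref{cl:embed}, every cell contains cells $Y,Y'$ with $Y$ sparse to $Y'$. Repeating inside $Y'$ gives cells $Y_t,\dots,Y_0$ with $Y_j$ sparse to $Y_i$ whenever $j>i$. One more application of the claim gives two cells that are sparse to each other. Repeating inside one of them gives any constant number $p$ of mutually sparse cells $W_1,\dots,W_p$.

Take $\varepsilon$ from Lemma~\ref{lem:mass} for $r$, and let $p>2/\varepsilon$. On subsets of $K=Z\cap\bigcup_iW_i$, define
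\[f(K')=\sum_i\delta(K'\cap W_i)/\delta(W_i).\]
Then $f(K)=p$, while $f(K\cap N[q])<2$ for all $q\in K$. So $K$ has $r$ pairwise anticomplete subsets with $f>2$, and hence with $\delta$ unbounded. One of them lies in $N[F]$ for some $F\subseteq L$ with $|F|\leq c$. But $N[F]$ is definable and meets at most $c$ blocks, a contradiction.
\end{proof}

\subsection{Removable sets}

In this subsection we work with a sequence of graphs $G$ and independent sets $S$. A subset of $V-S$ is \emph{$k$-thin} if it is $\frac1k$-tied to $S$. A set is \emph{$k$-removable} if it is the union of a $k$-thin set and a set $A\subseteq V-S$ with $\ell(A)\leq k$. We omit $k$ when it is bounded.

The union of two $k$-thin sets is $4k$-thin, as one sees by conditioning on the heavier set. So removable sets are closed under finite unions. The set $N(s)$ is removable for each $s\in S$.

The \emph{cost} of a family of nonempty sets is the least $k$ such that a $k$-removable set, together with at most $k$ more vertices, meets all its members. The family is \emph{cheap} if its cost is bounded. Finite unions of cheap families are cheap. Replacing each extra vertex $s\in S$ by $N(s)$ gives:
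\begin{quote}
$(\ast\ast)$ For every cheap family there is a removable $X$ such that any component of $G-X$ containing a member is a single vertex of $S$.
\end{quote}

\begin{lemma}\label{lem:pack}
Let $p,h$ be constants, and let $\cF_1,\dots,\cF_p$ be non-cheap families of sets of size at most $h$. Then there are pairwise anticomplete sets $F_i\in\cF_i$.
\end{lemma}
\begin{proof}
Write the members as $h$-tuples, repeating entries if necessary. We make two observations.

(i) \emph{Let $\cG$ be non-cheap, $b$ a position, and $k$ a constant. Let $D$ consist of the vertices $q$ for which the members of $\cG$ with $b$th entry outside $N[q]$ have cost at most $k$. Then $D$ is thin.}

Indeed, if $s\in D\cap S$, then $N[s]$ meets all of $\cG$ except a cheap subfamily. If $\{q,q'\}\subseteq D$ is a scattered pair, the removable set $N[q]\cap N[q']$ does the same. Both are impossible, so Lemma~\ref{lem:scattered} applies.

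(ii) \emph{Let $\cF,\cG$ be non-cheap and let $a,b$ be positions. Then there are non-cheap $\cF'\subseteq\cF$ and $\cG'\subseteq\cG$ such that, for every $a$th entry $q$ of a member of $\cF'$, the members of $\cG'$ with $b$th entry in $N(q)$ form a cheap family.}

Suppose not. Give each vertex of one color class of $T$ the family $\cF$ and position $a$. Give each vertex of the other class $\cG$ and $b$. Embed the vertices one at a time, beginning with the whole first class.

For the current vertex $x$, choose an entry $q$ from its family at its position. For each unembedded $y$, keep the members whose entry is in $N(q)$ if $xy\in E(T)$, and outside $N[q]$ otherwise. We claim that some choice leaves all these families non-cheap. If not, there is a constant $k$ such that every choice leaves some $y$ with cost at most $k$. For fixed $y$, the members responsible form a cheap family. This follows from (i) if $xy\notin E(T)$, and from our supposition if $xy\in E(T)$. So the family of $x$ would be cheap. Thus the embedding succeeds, a contradiction.

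Apply (ii) successively to $\cF_i,\cF_j$ for all $i<j$ and all $a,b$. Afterwards each member of $\cF_i$ touches only a cheap subfamily of $\cF_j$. Choose $F_1,\dots,F_p$ greedily.
\end{proof}

For a vertex $v$, let $\cP_v$ consist of the sets $\{v_1,\dots,v_t\}$ such that $vv_1\dots v_t$ is an induced path. By Lemma~\ref{lem:pack}, applied to $t$ copies of $\cP_v$, this family is cheap.

\begin{lemma}\label{lem:pair}
Let $m=d^2t+3$, and let $\{q_1,\dots,q_m\}$ be scattered. Then there are $i\neq j$ and a removable $X$ such that no component of $G-X$ touches both $q_i$ and $q_j$.
\end{lemma}
\begin{proof}
Let $X_0$ consist of the $q_i$ and all vertices adjacent to two of them. This set is removable. Let $\cF_{ij}$ be the family of interiors of induced $q_i$--$q_j$ paths that avoid $X_0$ and have fewer than $t$ vertices.

Suppose that some $\cF_{ij}$ is cheap. Apply $(\ast\ast)$ to $\cF_{ij}\cup\cP_{q_i}$ and add $X_0$ to the resulting set. A component touching both $q_i$ and $q_j$ contains a member of this family. It is therefore a common neighbor in $S$, which does not exist.

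Otherwise, each $\cF_{ij}$ has a non-cheap subfamily whose members all touch the same set $I_{ij}$ of fewer than $t$ of the vertices $q_l$. Map $V(T)$ injectively and at random to $\{q_1,\dots,q_m\}$. Since $d^2t/(m-2)<1$, for some such map no set $I_{ij}$ corresponding to an edge of $T$ contains a third image. Applying Lemma~\ref{lem:pack} to the subfamilies for these edges gives an induced subdivision of $T$.
\end{proof}

Consider a bramble whose members have at least two vertices. Let $C(X)$ be the component of $G-X$ containing a member, or $\emptyset$ if there is none. The \emph{price} of $Q\subseteq V$ is the least $k\geq1$ such that $C(X)$ is anticomplete to $Q$ for some $k$-removable $X$. It is finite, as $X=V-S$ shows. Since $C(X\cup X')\subseteq C(X)\cap C(X')$, the sets of bounded price are closed under finite unions.

\begin{lemma}\label{lem:price}
For every such bramble there is a thin set $Z$ such that all vertices outside $Z$ have bounded price.
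\end{lemma}
\begin{proof}
For $s\in S$, use $X=N(s)$. Let $m$ be as in Lemma~\ref{lem:pair}. Let $\tau$ be the maximum, over scattered $m$-element sets, of the least price of a vertex in the set; put $\tau=0$ if there is no such set. By Lemma~\ref{lem:pair}, $\tau$ is bounded. The vertices outside $S$ with price above $\tau$ form a thin set by Lemma~\ref{lem:scattered}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sep}}

Take a sequence of counterexamples $(G,S,K)$ with fixed $t$ and $\gamma$. For $K'\subseteq K$ and $E\subseteq V$, let $\sigma(K',E)$ be the least $\ell(A)$ over sets $A\supseteq K'$ that avoid $S\cap E$. This function is monotone and subadditive in each argument. Write $\sigma(E)=\sigma(K,E)$, and call $E$ \emph{hard} if $\sigma(E)$ is unbounded. By assumption, $V$ is hard.

\begin{claim}\label{cl:center}
There is a constant $\varepsilon>0$ with the following property. Let $p$ be a constant, $Y$ a definable set, and $E_1,\dots,E_p\subseteq Y$ hard sets. Then for some $v\in K\cap Y$, at least $\varepsilon p$ of the sets $E_i\cap N(v)$ are hard.
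\end{claim}
\begin{proof}
By Lemma~\ref{lem:tied} with every $L_j=S$, the set $K$ is $(r,s)$-concentrated over $S$. Take $\varepsilon$ from Lemma~\ref{lem:mass} for this $r$. As $V-Y$ is definable and avoids each $E_i$, the values $\sigma(K\cap Y,E_i)$ are unbounded. On subsets of $K\cap Y$, put
\[f(K')=\sum_i\sigma(K',E_i)/\sigma(K\cap Y,E_i).\]
If $s$ vertices of $S$ dominate $K'$, then all numerators are bounded. So the second outcome of Lemma~\ref{lem:mass} is impossible, and some $v\in K\cap Y$ has $f(K\cap Y\cap N[v])\geq\varepsilon p$. Each summand is at most $1$, so at least $\varepsilon p$ numerators are unbounded. Finally, $\sigma(K\cap N[v],E_i)\leq\sigma(E_i\cap N(v))+2$.
\end{proof}

\begin{claim}\label{cl:few}
The number of pairwise anticomplete connected hard sets is bounded by a constant.
\end{claim}
\begin{proof}
A \emph{$j$-tail} of a set $B$ is an induced path $x_1\dots x_j$ outside $B$ in which $x_1$, and no other vertex, has a neighbor in $B$. A $0$-tail is empty. A \emph{$j$-system} is a family of pairwise anticomplete sets, each consisting of a connected hard \emph{body} and a $j$-tail of that body. We bound the size of $j$-systems by downward induction on $j$. The claim is the case $j=0$.

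For $j=t$, suppose that there are $\lceil t/\varepsilon\rceil$ members. Obtain $Y$ from $V$ by deleting $N[\{x_2,\dots,x_t\}]$ for each tail. Claim~\ref{cl:center} gives $v\in Y$ with neighbors in $t$ bodies. This contradicts $(\ast)$.

Now let $j<t$, and let $m$ be a large constant. Take $\rho$ from Lemma~\ref{lem:common}, and put $b=t\rho+1$. Given a sufficiently large $j$-system, choose disjoint groups $\cA_1,\dots,\cA_m$ of members. Their sizes are constants, chosen from last to first, with $|\cA_i|$ sufficiently large in terms of $m$ and the later sizes.

In step $i=1,\dots,m$, we choose one member of $\cA_i$, give its body a \emph{new} $(j+1)$-tail, and discard the rest of $\cA_i$. Throughout, a member still means a body with its old tail. An undiscarded member is \emph{live} while fewer than $2b$ new tails touch it. We will ensure that each new tail touches
\begin{itemize}
\item at most $b-1$ live members outside its own group, and
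\item at most $2bt$ earlier new tails.
\end{itemize}
By the first property, at most $m/2$ undiscarded members ever cease to be live.

In step $i$, let $\cR$ be the family of live members outside $\cA_i$. Let $Y$ consist of the vertices that touch fewer than $2b$ new tails and lie outside $N[\{x_2,\dots,x_j\}]$ for every old tail in $\cA_i$. This set is definable. Let $Z$ consist of the vertices of $Y$ that lie in $N(M)$ for at least $\rho$ members $M\in\cR$.

The set $L=Y-Z$ contains all members of $\cR$ and all live bodies from $\cA_i$. By Lemma~\ref{lem:common}, $Z$ is concentrated over $L$, with constants depending only on $t$ and $|\cR|$. Lemma~\ref{lem:describe}, applied in $G[Y]$, gives a definable $A\supseteq Z$. The number of components of $G[L]$ that $A$ meets is bounded independently of $|\cA_i|$.

Suppose that the live bodies from $\cA_i$ lie in distinct components of $G[L]$. Then at least $2/\varepsilon$ of them avoid $A$. Claim~\ref{cl:center}, applied to $Y-A\subseteq L$, gives a vertex of $L$ with neighbors in two of these components, which is absurd. So two live bodies $B,B'$ from $\cA_i$ lie in one component $C$.

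Let $T'$ be the old tail of $B'$. In $G[C\cup T']$, take a shortest path from $B$ to the last vertex of $T'$, or to $B'$ if $j=0$. It has length at least $j+1$. Its first $j+1$ vertices outside $B$ form the new tail of $B$. Each of them lies in $L$ or in $T'$, so it touches fewer than $\rho$ members of $\cR$ and fewer than $2b$ earlier new tails. Both promised properties hold.

At the end, at least $m/2$ chosen members are live. Among these, draw an arc from one to another if the new tail of the first touches the body of the second, or touches its new tail and was built later. Out-degrees are at most $b+2bt$. So there is an independent set whose size is linear in $m$. Its bodies and new tails form a $(j+1)$-system, which is impossible for large $m$.
\end{proof}

Let $X\supseteq K$ be removable, say $X=A\cup Z$ with $A$ definable and $Z$ thin. Apply Lemmas~\ref{lem:tied} and~\ref{lem:describe} in $G-A$, which contains $S$. We obtain a definable superset of $X$ that meets boundedly many components of $G-X$. Consequently, \emph{the union of all but boundedly many components of $G-X$ is not hard.} In particular, every hard set has a hard intersection with some component of $G-X$.

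By Claim~\ref{cl:few}, we can choose a removable $X_0\supseteq K$ for which $G-X_0$ has the largest number of hard components. Let $C_0$ be one of them. For every removable $X\supseteq X_0$, each hard component of $G-X_0$ contains a hard component of $G-X$. By maximality, it contains exactly one.

Consider the connected sets $D\subseteq C_0$ with $\sigma(C_0-D)<\sigma(C_0)/2$. By subadditivity they pairwise intersect and have at least two vertices. We use $C(X)$ and prices for this bramble. For every removable $X\supseteq X_0$, the set $C(X)$ is the unique hard component of $G-X$ inside $C_0$, and
\begin{equation}\label{eq:rest}
C_0-C(X)\text{ is not hard.}
\end{equation}

Take $Z$ from Lemma~\ref{lem:price}. Let $P$ be an induced path in $C(X_0\cup Z)$ that touches every bramble member contained in that component. By~\eqref{eq:rest}, $P$ has unbounded price. Each of its vertices has bounded price.

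Any subpath of unbounded price splits into two such subpaths. To see this, take the shortest prefix whose price is at least that of the remaining suffix. This prefix has unbounded price. By minimality, so does the suffix extended by one vertex, and hence so does the suffix itself.

Splitting repeatedly and dropping end vertices gives pairwise anticomplete subpaths $I_1,\dots,I_m$ of unbounded price, where $m=2t^3$. Let $Q$ consist of the first $t$ vertices of each $I_i$. Choose a removable $X_1\supseteq X_0$ with $C(X_1)$ anticomplete to $Q$. By $(\ast)$, every vertex outside $N[Q]$ touches fewer than $t$ of the subpaths.

Apply Claim~\ref{cl:center} to $Y=V-N[Q]$ and the single hard set $C(X_1)$. We get $v\in K-N[Q]$ such that $N(v)\cap C_0$ is hard. Note that $v\notin C_0$. By~\eqref{eq:rest}, $v$ has a neighbor in $C(X)$ for every removable $X\supseteq X_0$.

Let $\cF_i$ be the family of connected subsets of $C(X_1)$ that have at most $t$ vertices, contain a neighbor of $v$, and touch $I_i$. This family is not cheap. Otherwise, by $(\ast\ast)$, there is a removable $X\supseteq X_1$ such that $C(X)$ contains no member of $\cF_i\cup\cP_v$. But $C(X)$ touches both $v$ and $I_i$, so a shortest path from $v$ through $C(X)$ to $C(X)\cap N[I_i]$ provides such a member.

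Pass to non-cheap subfamilies so that all members of $\cF_i$ touch the same subpaths. There are fewer than $t^2$ of these. Since $m=2t^3$, we can choose $t$ indices so that, for distinct chosen $i$ and $j$, the members of $\cF_i$ are anticomplete to $I_j$. Lemma~\ref{lem:pack} gives pairwise anticomplete sets $F_i\in\cF_i$ for the chosen indices.

The $t$ sets $F_i\cup I_i$ are connected and pairwise anticomplete, and each contains a neighbor of $v$. Neither $v$ nor $F_i$ touches the first $t$ vertices of $I_i$. This contradicts $(\ast)$ and proves Theorem~\ref{thm:sep}.\qed

\subsection{Proofs of Theorems~\ref{thm:containers} and~\ref{thm:cs} and Corollary~\ref{cor:alg}}

\begin{proof}[Proof of Theorem~\ref{thm:cs}]
Choose $t$ so that $T$ contains an induced $H$. Take $c$ from Theorem~\ref{thm:sep} for $\gamma=1/2$, and list all sets $A$ with $\ell(A)\leq c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:containers}]
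We may assume that $t\geq3$, so $G$ is $T$-free. Call a set \emph{heavy} if it has more than half of the total weight.

For a constant $k$, consider all pairs $A_1,A_2$ with $\ell(A_1),\ell(A_2)\leq k$. Run the algorithm of Theorem~\ref{thm:bmnp} on $G-A_1$, obtaining $Q$ and a decomposition. Put $Y=V-A_1-A_2$, and output $Y$ if no heavy component of $G[Y]$ meets $N[Q]$. To decompose $G[Y]$, restrict the computed decomposition to the heavy component, if there is one, and add an isolated vertex of $H$ for each other component. No particle is heavy.

We claim that for some $k=k(t)$ this list covers every independent set. Otherwise, take a sequence of counterexamples with uncovered independent sets $S$. The heavy connected sets form a bramble whose members have at least two vertices. Let $Z$ be given by Lemma~\ref{lem:price}.

By Theorem~\ref{thm:sep}, some definable $A_1\supseteq Z$ avoids $S$. The set $Q$ computed for $G-A_1$ has bounded size and avoids $Z$. So $C(X)$ is anticomplete to $Q$ for some removable $X$. By Theorem~\ref{thm:sep} again, some definable $A_2\supseteq X$ avoids $S$. Any heavy component of $G-A_1-A_2$ lies in $C(X)$. Thus the pair $A_1,A_2$ produces a set containing $S$, a contradiction.
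\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alg}]
Apply Theorem~\ref{thm:containers} with unit weights. Given an extended strip decomposition and the optimum in each particle, \textsc{MWIS} can be solved in polynomial time~\cite{CPPT}. So the problem reduces to $n^{O(1)}$ instances with at most $n/2$ vertices, which gives the first assertion.

For counting we use the fully polynomial randomized approximation scheme for perfect matchings in general graphs~\cite{PM}. By the standard weight gadgets and self-reduction, it allows approximate counting and sampling of matchings with nonnegative rational edge weights. We may assume that $\xi\geq2^{-n}$, as otherwise exhaustive search suffices. We recursively construct an estimate of the sum and an approximate sampler.

Fix a listed set $Y$ with decomposition $(H,\eta)$. An independent set meets at most one interface at each vertex of $H$. Fix which interfaces it meets, and call them \emph{occupied}. The set is then a free combination of
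\begin{itemize}
\item for each edge $xy$ with set $O$ of occupied ends, an independent set of $A^O_{xy}$ meeting the occupied interfaces;
\item for each vertex $x$ with no occupied interface, an independent set of $\eta(x)$;
\item for each triangle $xyz$ with no doubly occupied edge, an independent set of $\eta(xyz)$.
\end{itemize}
The constraint in the first item is removed by summing over the least chosen vertex in each occupied interface. This leaves polynomially many instances on induced subgraphs of particles.

For each $xy\in E(H)$, add to $H$ a new vertex adjacent to $x$ and $y$. Occupation patterns correspond bijectively to matchings in the resulting graph: $xy$ represents two occupied ends, and each new edge represents one. Relative to the empty pattern, the weight of a pattern is a product of nonnegative edge weights, which are sums and ratios of recursively estimated quantities. So we can count and sample in $G[Y]$.

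To sample in $G$, choose $Y$ in proportion to its estimate and sample an independent set in it. Accept if $Y$ is the first listed set containing the sample. The acceptance probability is at least $n^{-O(1)}$. Thus $n^{O(1)}$ trials produce a sample except with exponentially small probability, and repeated trials estimate the sum for $G$.

Each level multiplies the relative and total variation errors by $n^{O(1)}$. One sample needs $n^{O(1)}$ samples from the next level. Each estimate is computed once, and there are $n^{O(\log n)}$ instances. Starting with errors and failure probabilities $\xi n^{-C\log n}$, for a large constant $C$, gives the stated bound.
\end{proof}

\end{document}
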